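# Geometry-independent exponential convergence of edge elements for time-harmonic Maxwell equations in inhomogeneous media

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maxwell fields in composite media are singular where material interfaces meet, and such media often contain very thin layers. In the known error estimates, either the rate is limited by the low regularity or the constants depend on the shapes of the subdomains. We show that both limitations can be removed for polyhedral media in three dimensions. Let the interfaces lie in $n$ planes, let $\kappa$ control the coefficients, and let $\omega$ be the frequency. For every $\lambda\ge\log(n\kappa\omega)$ we construct a conforming edge element space of dimension at most $C_\Omega(n\kappa)^C(\omega+\lambda)^3\lambda^3$ that approximates the field with error $e^{-\lambda}$, relative to the size of the field and the source. The constants do not depend on the positions of the planes, so layers, wedges and junctions may degenerate in any manner. A least-squares method attains this accuracy at every nonresonant frequency. For lossless media, the standard indefinite Galerkin method attains it outside a set of frequencies of measure at most $e^{-\lambda}$. The main tool is a group of interface-preserving bi-Lipschitz flows along which the field is uniformly analytic.

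## 1. Introduction

Coatings, laminates and printed circuits lead to electromagnetic problems in which many materials meet at edges and corners, and in which some parts are extremely thin. An error analysis meant for such devices cannot assume that the field is regular. Its constants should also survive when a layer shrinks or a wedge closes. This article gives such an analysis for arbitrary polyhedral media.

### 1.1. The time-harmonic Maxwell equation and its discretization

On a Lipschitz polyhedron $\Omega\subset\mathbb R^3$, consider

$$
\operatorname{curl}H+i\omega\varepsilon E=J,\qquad \operatorname{curl}E-i\omega\mu H=0\quad\text{in }\Omega,\qquad E\times\mathbf n=0\quad\text{on }\partial\Omega. \tag{1.1}
$$

The permittivity $\varepsilon$ and permeability $\mu$ are matrix valued and jump across interfaces. A conductivity may be included in the imaginary part of $\varepsilon$. Eliminating $H$ gives

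$$
a(E,v):=(\mu^{-1}\operatorname{curl}E,\operatorname{curl}v)-\omega^2(\varepsilon E,v)=i\omega(J,v)\qquad\forall v\in H_0(\operatorname{curl};\Omega), \tag{1.2}
$$

which is indefinite for lossless media.

In general the solution is only in $H^\theta$, and $\theta>0$ can be arbitrarily small [9]. Chen, Guo and Wei [7] analyzed a lowest order virtual element method for the planar version of (1.2) on polygonal meshes. They obtain the rate $h^\theta$ for $\theta\in(1/2,1]$. Their subdomains satisfy a plumpness condition, and the admissible thinness of their elements depends on $\theta$. Related methods on cut meshes appear in [5, 6]. On a fixed polyhedron, anisotropic grading restores higher algebraic rates for edge elements [4].

Exponential convergence of $hp$ methods is known for elliptic problems in polygons and polyhedra [10, 14, 23], and for Maxwell equations in polygons [11]. A frequency-explicit $hp$ analysis for media with smooth interfaces is given in [19]. In all these works the geometry is fixed and enters the constants. Gradient bounds independent of the distance between interfaces are known for elliptic equations with smooth inclusions [17, 18], but they do not cover junctions. We know of no published exponential estimate for (1.1) with three-dimensional polyhedral junctions, even for a fixed medium.

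### 1.2. The main results of this paper

Suppose that the interfaces and $\partial\Omega$ lie in $n$ planes, and that the coefficients are controlled by a number $\kappa$ as in Assumption 1 below. Our results are the following.

- **Geometry-independent approximation (Theorem 4.1).** We construct an interface-fitted mesh of convex polyhedra and a conforming edge element space on it. For every $\lambda\ge\log(n\kappa\omega)$, the relative accuracy $e^{-\lambda}$ is reached with
$$
N\le C_\Omega\,(n\kappa)^C\,(\omega+\lambda)^3\lambda^3 \tag{1.3}
$$
unknowns. Here $C$ is absolute and $C_\Omega$ depends only on the outer domain. No thickness, angle, plumpness or regularity condition is imposed on the medium.

- **Error estimates for the indefinite problem (Theorems 4.2 and 4.3).** A least-squares method achieves (1.3) whenever (1.1) is well posed, and the stability constant enters only through its logarithm. For lossless media, the Galerkin method for (1.2) achieves (1.3) outside an exponentially small set of frequencies.

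- **Uniform analytic regularity (Lemma 3.2).** Three commuting bi-Lipschitz flows preserve all interfaces and act transitively on each cell of a decomposition of $\Omega$. Along them, every solution is analytic in a strip whose width depends only on $n$ and $\kappa$.

For fixed $n,\kappa,\omega$, the error is thus $O(\exp(-cN^{1/6}))$, uniformly over all media. At fixed accuracy the count is $O(\omega^3\log^3\omega)$, which is optimal up to the logarithm.

Several ingredients are classical. The cells form a cylindrical decomposition [8] and are parametrized by Duffy maps [12]. Holomorphic dependence on a deformation is the idea behind dilation analyticity [1] and shape holomorphy [15]. The filter of Section 3.3 comes from sampling theory [21]. Lemma 3.4 is the argument of [3] with the constants tracked. Discarding a small set of frequencies is in the spirit of [16]. The new points are the uniform bounds for the flows, their use to prove regularity without any description of the singularities, and an interpolation procedure that is stable on collapsing cells.

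Section 2 collects the assumptions. Section 3 defines the discrete spaces and states the basic estimates. Section 4 proves the error estimates. The two principal lemmas are proved in Section 5, and a smoothing lemma in the appendix.

## 2. Preliminaries

We scale $\Omega$ so that $\operatorname{diam}\Omega<1$, and we assume $\omega\ge1$. A smaller frequency can be absorbed into the coefficients.

**Assumption 1.** There are $n$ planes, including those that carry the faces of $\Omega$, which cut $\Omega$ into open convex pieces $\Omega_j$. There are numbers $\kappa\ge2$ and $J_0\ge0$ such that, on each piece, the following hold.

- **(A1)** $\operatorname{Re}(\varepsilon\zeta\cdot\bar\zeta)\ge\kappa^{-1}|\zeta|^2$ and $\operatorname{Re}(\mu\zeta\cdot\bar\zeta)\ge\kappa^{-1}|\zeta|^2$ for all $\zeta\in\mathbb C^3$.
- **(A2)** $\varepsilon$, $\mu$ and $J$ extend holomorphically to $\{z\in\mathbb C^3:\operatorname{dist}(z,\Omega_j)<1/\kappa\}$. On this set
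$$
|\varepsilon(z)|\le\kappa,\qquad |\mu(z)|\le\kappa,\qquad |J(z)|\le J_0e^{\kappa\omega|\operatorname{Im}z|}.
$$

This covers piecewise constant anisotropic media with piecewise polynomial or plane-wave sources.

The letter $C$ denotes absolute constants, $C_\Omega$ denotes constants depending only on $\Omega$, and

$$
\mathsf C\ \text{ denotes quantities of the form }\ C_\Omega(n\kappa)^C .
$$

All three may change from line to line. We write $\|\cdot\|$ for the $L^2(\Omega)$ norm and $\|\cdot\|_\infty$ for the $L^\infty(\Omega)$ norm. Let

$$
\mathcal X=H_0(\operatorname{curl};\Omega)\times H(\operatorname{curl};\Omega),\qquad \|V\|_{\rm curl}=\|V\|+\|\operatorname{curl}V\|.
$$

The curl, pull-backs and cross products act on each member of a pair. Put $U=(E,H)$, $F=(J,0)$, $m=\operatorname{diag}(\varepsilon,\mu)$ and $\mathcal R(V_1,V_2)=(V_2,-V_1)$. Then (1.1) reads

$$
\operatorname{curl}U=\mathcal R(i\omega mU-F),\qquad U\in\mathcal X. \tag{2.1}
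$$

We measure the size of a solution by

$$
A=\|U\|+J_0 ,
$$

so that $\|U\|_{\rm curl}\le C\kappa\omega A$.

Let $Q$ be the orthogonal projection of $L^2(\Omega)^6$ onto the closed subspace $\mathcal G=\nabla H^1_0(\Omega)\times\nabla H^1(\Omega)$. Integration by parts gives

$$
Q\,\mathcal R^{-1}\operatorname{curl}V=0\qquad\forall V\in\mathcal X. \tag{2.2}
$$

We use three known facts. They involve only $\Omega$, not the medium.

- **(F1)** $Q$ is bounded on $H^{1/4}(\Omega)^6$. This is the $H^{5/4}$ regularity of the Dirichlet and Neumann Laplacians on Lipschitz domains [22].
- **(F2)** $\|(I-Q)V\|_{H^{1/4}}\le C_\Omega\|V\|_{\rm curl}$ for $V\in\mathcal X$ [2, Proposition 3.7].
- **(F3)** For $0<\delta\le\delta_0(\Omega)$ there are commuting mollifiers $\mathcal M_\delta,\mathcal M'_\delta$ on $L^2(\Omega)^6$ [13]. The first maps into $C_c^\infty(\Omega)^3\times C^\infty(\overline\Omega)^3$, and $\operatorname{curl}\mathcal M_\delta V=\mathcal M_\delta'\operatorname{curl}V$ on $\mathcal X$. Both satisfy
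$$
\|\mathcal MV\|\le C_\Omega\|V\|,\qquad \|\mathcal MV-V\|\le C_\Omega\delta^{1/4}\|V\|_{H^{1/4}},\qquad \|\mathcal MV\|_\infty\le C_\Omega\delta^{-3/2}\|V\|.
$$
The last bound is the Cauchy–Schwarz inequality, since these operators average over balls of radius comparable to $\delta$.

## 3. The edge element scheme

### 3.1. The mesh and the discrete spaces

Take the origin in $\Omega$. For a unit vector $\nu$, the unit vectors $e$ with $|e\cdot\nu|<1/(2n)$ fill a fraction $1/(2n)$ of the sphere. We can therefore choose the $x_3$-axis so that each of the $n$ planes is the graph of an affine function of $(x_1,x_2)$ with slope at most $2n$. Let $\mathcal F_3$ consist of these functions and the constants $\pm1$.

Two different members of $\mathcal F_3$ agree on a line or nowhere. By the same counting on the circle, after a rotation about the $x_3$-axis each such line is the graph of an affine function of $x_1$ with slope at most $Cn^2$. Let $\mathcal F_2$ consist of these functions and the constants $\pm1$.

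Truncate the members of $\mathcal F_2$ and $\mathcal F_3$ to $[-1,1]$ and sort their values at each point. This gives continuous functions

$$
-1=g_0(x_1)\le\dots\le g_{n_2}(x_1)=1,\qquad -1=h_0(x_1,x_2)\le\dots\le h_{n_3}(x_1,x_2)=1.
$$

Let $-1=a_0<\dots<a_{n_1}=1$ consist of $\pm1$ and the points of $(-1,1)$ where two different members of $\mathcal F_2$ agree. Then $n_1n_2n_3\le Cn^7$.

On $[a_{i-1},a_i]$ no two members of $\mathcal F_2$ change order, so each $g_j$ coincides there with one of them. Likewise, each $h_k$ coincides with a member of $\mathcal F_3$ on each of the possibly degenerate trapezoids $\{a_{i-1}\le x_1\le a_i,\ g_{j-1}\le x_2\le g_j\}$.

Let $\mathcal B=[-1,1]^3$ and $\widehat{\mathcal B}=[0,n_1]\times[0,n_2]\times[0,n_3]$. For $\xi=(i-1,j-1,k-1)+y$ with $y\in[0,1]^3$, define $x=\chi(\xi)$ by

$$
\begin{aligned}
x_1&=(1-y_1)\,a_{i-1}+y_1\,a_i,\\
x_2&=(1-y_2)\,g_{j-1}(x_1)+y_2\,g_j(x_1),\\
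x_3&=(1-y_3)\,h_{k-1}(x_1,x_2)+y_3\,h_k(x_1,x_2).
\end{aligned} \tag{3.1}
$$

The map $\chi$ is continuous, sends $\widehat{\mathcal B}$ onto $\mathcal B$, and sends $\partial\widehat{\mathcal B}$ into $\partial\mathcal B$. On each unit cube it is affine in each $y_i$ separately. So are the nonnegative gaps

$$
\ell_1=a_i-a_{i-1},\qquad \ell_2=g_j-g_{j-1},\qquad \ell_3=h_k-h_{k-1}.
$$

Differentiating (3.1) gives

$$
D\chi=T(y)\operatorname{diag}(\ell_1,\ell_2,\ell_3). \tag{3.2}
$$

Here $T$ is lower triangular with unit diagonal, and its entries involve only $y$ and the slopes. The entries of $T$ and $T^{-1}$ are polynomials in $y$ of bounded degree, with coefficients at most $Cn^3$.

Each $\ell_k$ is a combination, with nonnegative coefficients, of the eight products of $y_i$ or $1-y_i$. Hence

$$
y_i'\le\vartheta y_i\ \text{ and }\ 1-y_i'\le\vartheta(1-y_i)\ \text{ for all }i\quad\Longrightarrow\quad \ell_k(y')\le\vartheta^3\ell_k(y). \tag{3.3}
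$$

This inequality replaces every assumption on shape.

Call a unit cube *regular* if $\ell_1\ell_2\ell_3\not\equiv0$ on it. Then $\chi$ maps its interior diffeomorphically onto an open convex polyhedron, called a *cell*, which meets none of the $n$ planes. The cells are disjoint and their closures cover $\mathcal B$. Each cell lies in one $\Omega_j$ or outside $\Omega$.

For $L\ge3$, divide $[0,1]$ at the points $2^{-l}$ and $1-2^{-l}$, $l=1,\dots,L$. Products of these intervals divide each unit cube into $8L^3$ *boxes*. The *elements* are the images of the boxes whose cell lies in $\Omega$. They are convex polyhedra, possibly with collapsed edges.

For $p\ge1$, let $V_{L,p}$ consist of all $v\in H(\operatorname{curl};\Omega)$ such that, on each of these boxes,

$$
D\chi^{T}(v\circ\chi)\in\mathbb Q_{p-1,p,p}\times\mathbb Q_{p,p-1,p}\times\mathbb Q_{p,p,p-1}.
$$

This is the usual mapped hexahedral Nédélec space [20]. Set $\mathcal X_{L,p}=\mathcal X\cap(V_{L,p}\times V_{L,p})$. These spaces increase with $L$ and $p$, and

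$$
\dim\mathcal X_{L,p}\le Cn^7L^3p^3. \tag{3.4}
$$

### 3.2. Interface-preserving flows

Let

$$
\varphi_\tau(y)=\frac{ye^\tau}{1-y+ye^\tau},\qquad y\in[0,1].
$$

This is translation by $\tau$ in the variable $\log(y/(1-y))$. For $t\in\mathbb R^3$, let $\widehat\Phi_t$ act on every unit cube by $y_i\mapsto y_i'=\varphi_{t_i}(y_i)$. The ratios $y_i'/y_i$ and $(1-y_i')/(1-y_i)$ lie in $[e^{-|t|},e^{|t|}]$, and their product is $\varphi_{t_i}'(y_i)$.

**Lemma 3.1.** *There is a group $(\Phi_t)_{t\in\mathbb R^3}$ of bi-Lipschitz homeomorphisms of $\mathcal B$ with $\Phi_t\circ\chi=\chi\circ\widehat\Phi_t$. It preserves $\Omega$ and every cell, and has the following properties.*

*(a) The pull-backs $\Phi_t^*V=D\Phi_t^T(V\circ\Phi_t)$ form a strongly continuous group on $\mathcal X$, with norms at most $\mathsf Ce^{C|t|}$.*

*(b) For $x$ in a cell, $\Phi_t(x)$ and $D\Phi_t(x)$ extend holomorphically to complex $|t|<1/2$, and*

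$$
|\Phi_t(x)-x|\le C|t|,\qquad |D\Phi_t(x)-I|\le\mathsf C|t|.
$$

*Proof.* We first check that $\Phi_t$ is well defined. Suppose $\chi(\xi)=\chi(\xi')$. Then $\xi_1=\xi_1'$. Since $x_2$ is nondecreasing in $\xi_2$, the gap $g_j-g_{j-1}$ vanishes at $x_1$ whenever $(j-1,j)$ meets the open interval between $\xi_2$ and $\xi_2'$. By (3.3), these gaps still vanish after $\xi_1$ is moved. The moved values of $\xi_2$ and $\xi_2'$ stay in the same closed unit intervals, so the two images have the same $x_2$. The same argument with the gaps $h_k-h_{k-1}$ shows that they have the same $x_3$.

Since $\chi$ is a quotient map, $\Phi_t$ is continuous. Its inverse is $\Phi_{-t}$. It preserves the cells, and hence $\Omega$. On a cell, (3.2) gives

$$
D\Phi_t=T(y')\operatorname{diag}(d_1,d_2,d_3)\,T(y)^{-1},\qquad d_i=\varphi_{t_i}'(y_i)\frac{\ell_i(y')}{\ell_i(y)}. \tag{3.5}
$$

By (3.3), $e^{-C|t|}\le d_i\le e^{C|t|}$, so $|D\Phi_t|\le\mathsf Ce^{C|t|}$. This is a global Lipschitz bound, because $\Phi_t$ is continuous and finitely many closed convex cells cover the convex set $\mathcal B$. The norm bound in (a) follows from the covariant change of variables for $H(\operatorname{curl})$.

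For complex $|t|<1/2$, the ratios $y_i'/y_i$ and $(1-y_i')/(1-y_i)$ are holomorphic and equal to $1+O(|t|)$, uniformly in $y$. The quotient $\ell_i(y')/\ell_i(y)$ is a convex combination of products of these ratios. Hence $d_i=1+O(|t|)$. Also $|T(y')-T(y)|\le Cn^3|t|$, and the polynomial $\chi$ has bounded coefficients in $y$. With (3.5), this proves (b). Strong continuity follows from (b) and the density of continuous functions in $L^2$. ∎

### 3.3. Basic estimates

The first estimate shows that the flows see no singularities. Let $e_1,e_2,e_3$ be the coordinate vectors of $\mathbb R^3$.

**Lemma 3.2.** *There is $\rho\in(0,1]$ with $1/\rho\le\mathsf C$ such that the following holds for every solution $U$ of (2.1) and each $i=1,2,3$. The orbit $U_t=\Phi_{te_i}^*U$ extends to an $\mathcal X$-valued holomorphic function near the strip $|\operatorname{Im}t|\le\rho$. On this strip,*

$$
\|U_t\|_{\rm curl}\le\mathsf C\,e^{\mathsf C\omega}\,e^{C|\operatorname{Re}t|}A.
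$$

The solution is too rough to be interpolated directly. We will therefore mollify it, and then restore its analyticity along the flows with a filter. For a bandwidth $b\ge1$, define

$$
k(z)=\frac{\sin(bz)}{\pi z}\,e^{-z^2},\qquad S_i=\int_{\mathbb R}k(t)\,\Phi_{te_i}^*\,dt,\qquad S=S_1S_2S_3 .
$$

The kernel is entire and satisfies

$$
|k(z)|\le b\,e^{b|\operatorname{Im}z|+|\operatorname{Im}z|^2}e^{-|\operatorname{Re}z|^2}. \tag{3.6}
$$

By Lemma 3.1(a), each $S_i$ has norm at most $\mathsf Cb$ on $\mathcal X$.

**Lemma 3.3.** *For every $w\in C_c^\infty(\Omega)^3\times C^\infty(\overline\Omega)^3$ there is $V\in\mathcal X_{L,p}$ with*

$$
\|Sw-V\|_{\rm curl}\le\mathsf C\,p^C\big(e^{Cb}2^{-p}+b^32^{-L/2}\big)\big(\|w\|_\infty+\|\operatorname{curl}w\|_\infty\big).
$$

Lemmas 3.2 and 3.3 are proved in Section 5. The last estimate, proved in Appendix A, is the only place where Sobolev regularity is used. A very small exponent suffices.

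**Lemma 3.4.** *There is $s\in(0,1/4]$ with $1/s\le\mathsf C$ such that, for every solution $U$ of (2.1) and $0<\delta\le\delta_0$, the field $w=\mathcal M_\delta U$ satisfies*

$$
\|U-w\|_{\rm curl}\le\mathsf C\omega^2\delta^sA,\qquad \|w\|_\infty+\|\operatorname{curl}w\|_\infty\le\mathsf C\omega\,\delta^{-3/2}A.
$$

## 4. Error estimates

Assumption 1 is in force throughout. The first theorem does not require uniqueness for (2.1), so it also applies to eigenmodes, with $J_0=0$.

**Theorem 4.1.** *There is $\mathsf C_0=C_\Omega(n\kappa)^C$ with the following property. If*

$$
\lambda\ge\log(n\kappa\omega),\qquad L\ge\mathsf C_0\lambda,\qquad p\ge\mathsf C_0(\omega+\lambda),
$$

*then every solution $U$ of (2.1) satisfies*

$$
\inf_{V\in\mathcal X_{L,p}}\|U-V\|_{\rm curl}\le e^{-\lambda}\big(\|U\|+J_0\big).
$$

*For the smallest admissible $L$ and $p$, the dimension of $\mathcal X_{L,p}$ obeys (1.3).*

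*Proof.* We first show that the filter almost reproduces $U$. By Lemma 3.2, the integral defining $S_iU$ can be moved to the line $\operatorname{Im}t=-\rho$. Write the sine as a difference of exponentials and move the term containing $e^{ibt}$ to $\operatorname{Im}t=\rho$. The residue at $0$ is $U$, so

$$
S_iU-U=\frac1{2\pi i}\int_{\operatorname{Im}t=\rho}e^{ibt-t^2}U_t\,\frac{dt}t-\frac1{2\pi i}\int_{\operatorname{Im}t=-\rho}e^{-ibt-t^2}U_t\,\frac{dt}t.
$$

Hence $\|S_iU-U\|_{\rm curl}\le\mathsf Ce^{\mathsf C\omega-\rho b}A$. Since

$$
I-S=(I-S_1)+S_1(I-S_2)+S_1S_2(I-S_3),
$$

we obtain

$$
\|U-SU\|_{\rm curl}\le\mathsf Cb^2e^{\mathsf C\omega-\rho b}A. \tag{4.1}
$$

Take $w$ from Lemma 3.4 and then $V$ from Lemma 3.3. Decompose

$$
U-V=(U-SU)+S(U-w)+(Sw-V).
$$

By (4.1) and these two lemmas,

$$
\|U-V\|_{\rm curl}\le\mathsf C\omega^2A\Big[b^2e^{\mathsf C\omega-\rho b}+b^3\delta^s+\delta^{-3/2}p^Ce^{Cb}2^{-p}+\delta^{-3/2}p^Cb^32^{-L/2}\Big]. \tag{4.2}
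$$

Now choose, in this order,

$$
b=\mathsf C_1(\omega+\lambda),\qquad \delta=e^{-\mathsf C_2\lambda},\qquad p=\lceil\mathsf C_3(\omega+\lambda)\rceil,\qquad L=\lceil\mathsf C_4\lambda\rceil.
$$

We have $1/\rho,\,1/s\le\mathsf C$ and $\log(\omega+\lambda)\le2\lambda$, and every fixed $\mathsf C$ satisfies $\log\mathsf C\le C_\Omega\lambda$. Thus $\mathsf C_j$ can be taken of the form $C_\Omega(n\kappa)^C$, and large enough that the $j$th term of (4.2), including the prefactor, is at most $e^{-\lambda}A/4$.

Larger $L$ and $p$ are covered because the spaces are nested. The dimension bound follows from (3.4). ∎

We next turn this into estimates for discrete solutions. Define

$$
\mathcal LV=i\omega mV-\mathcal R^{-1}\operatorname{curl}V,
$$

so that (2.1) is $\mathcal LU=F$.

**Theorem 4.2.** *Suppose that $\mathcal L:\mathcal X\to L^2(\Omega)^6$ is invertible, with $\|\mathcal L^{-1}G\|\le C_{\rm st}\|G\|$. Let*

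$$
\lambda\ge\log\big(n\kappa\omega(1+C_{\rm st})\big),\qquad L\ge3\mathsf C_0\lambda,\qquad p\ge\mathsf C_0(\omega+3\lambda).
$$

*Then $\|\mathcal LV-F\|$ has a unique minimizer $U_N$ over $\mathcal X_{L,p}$, and*

$$
\|U-U_N\|_{\rm curl}\le e^{-\lambda}J_0.
$$

*Proof.* For $V\in\mathcal X$,

$$
\|\mathcal LV\|\le\kappa\omega\|V\|_{\rm curl},\qquad \|V\|_{\rm curl}\le(1+2\kappa\omega C_{\rm st})\|\mathcal LV\|.
$$

So the minimizer exists, is unique, and satisfies

$$
\|U-U_N\|_{\rm curl}\le\kappa\omega(1+2\kappa\omega C_{\rm st})\inf_{V\in\mathcal X_{L,p}}\|U-V\|_{\rm curl}.
$$

Also $A\le(1+C_{\rm st})J_0$. Both $1+2\kappa\omega C_{\rm st}$ and $\kappa\omega(1+C_{\rm st})$ are at most $e^\lambda$. Apply Theorem 4.1 with $3\lambda$ in place of $\lambda$. ∎

If $\varepsilon$ and $\mu$ are Hermitian, the spectral theorem gives $C_{\rm st}\le\kappa/\operatorname{dist}(\omega,\Sigma)$, where $\Sigma$ consists of $0$ and the resonant frequencies. The cost of approaching a resonance is therefore polylogarithmic. In this lossless case we can also treat the Galerkin method itself.

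**Theorem 4.3.** *Let $\varepsilon$ and $\mu$ be Hermitian and independent of $\omega$. Let $\omega_*\ge1$ and $\lambda\ge\log(n\kappa\omega_*)$. There are $L,p$, with*

$$
\dim\mathcal X_{L,p}\le\mathsf C(\omega_*+\lambda)^3\lambda^3,
$$

*and a set $Z\subset\mathbb R$ of measure at most $e^{-\lambda}$, independent of the source, such that the following holds for every $\omega\in[1,\omega_*]\setminus Z$. The Galerkin discretization of (1.2) in $V_{L,p}\cap H_0(\operatorname{curl};\Omega)$ has a unique solution $E_N$. For every solution $U=(E,H)$ of (2.1),*

$$
\|E-E_N\|_{\rm curl}\le e^{-\lambda}\big(\|U\|+J_0\big).
$$

*Proof.* Take the smallest space given by Theorem 4.1 for the parameters $\omega_*$ and $C_*\lambda$, with $C_*\ge1$ to be chosen. Its dimension is $N\le C_*^6e^{C_\Omega\lambda}$.

Let $\omega_j\ge0$ be the discrete eigenfrequencies of (1.2). There are at most $N$ of them. Put $d=e^{-\lambda}/(2N)$, and let $Z$ be the $d$-neighborhood of the $\omega_j$.

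Use the norm

$$
\|v\|_*^2=(\mu^{-1}\operatorname{curl}v,\operatorname{curl}v)+(\varepsilon v,v),
$$

which is equivalent to $\|v\|_{\rm curl}$ up to a factor $C\kappa^{1/2}$. In this norm the form $a$ has continuity constant at most $\omega^2$. For $\omega\notin Z$, expansion in discrete eigenfunctions shows that the discrete inf-sup constant is

$$
\min_j\frac{|\omega_j^2-\omega^2|}{1+\omega_j^2}\ \ge\ \min_j\frac{|\omega_j-\omega|}{2\omega+|\omega_j-\omega|}\ \ge\ \frac d{3\omega}.
$$

Thus $E_N$ exists and is unique. Galerkin orthogonality and Theorem 4.1 give

$$
\|E-E_N\|_{\rm curl}\le C\kappa\,(1+3\omega^3/d)\,e^{-C_*\lambda}A\le C_*^6\,e^{(C_\Omega-C_*)\lambda}A.
$$

A sufficiently large $C_*$, depending only on $\Omega$, finishes the proof. ∎

**Remark 4.4.** We comment on the scope of these results.

- The factor $\omega^3$ in (1.3) is necessary. The space of Theorem 4.1 serves all frequencies in $[1,\omega]$. For large $\omega$, a homogeneous cube has at least $c\omega^3$ orthonormal modes in that range. A subspace within distance $1/2$ of each of them has dimension at least $\frac34c\omega^3$.
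- Curved media are covered when they are images of polyhedral ones under a fixed bi-Lipschitz map that is analytic on the closure of each of finitely many polyhedral pieces. Pulling back changes only $\kappa$, $J_0$ and the set of planes. Tangential contacts between curved interfaces are not covered.
- The constants depend on $\Omega$, so uniformity holds for thin material layers but is not claimed for thin perfect conductors.
- The exponent of $n\kappa$ is large and has not been optimized. For scalar problems on a fixed polyhedron, the better rate $\exp(-cN^{1/5})$ is known [23].
- The theorems count unknowns and assume exact integration. We make no claim about conditioning or practical efficiency, and we report no computations.

## 5. Proofs of Lemmas 3.2 and 3.3

### 5.1. Proof of Lemma 3.2

Fix $i$ and write $\Phi_t$ for $\Phi_{te_i}$. The plan is to show that the orbit, modulo gradients, solves an ordinary differential equation in $L^2$ with bounded holomorphic coefficients.

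*Step 1: the transformed equation.* For real $t$, pulling back (2.1) gives

$$
\operatorname{curl}U_t=\mathcal R(i\omega m_tU_t-F_t), \tag{5.1}
$$

where, blockwise,

$$
m_t=(\det D\Phi_t)\,D\Phi_t^{-1}(m\circ\Phi_t)D\Phi_t^{-T},\qquad F_t=(\det D\Phi_t)\,D\Phi_t^{-1}(F\circ\Phi_t).
$$

The flow preserves each cell, so $m\circ\Phi_t$ and $F\circ\Phi_t$ involve only the analytic data of one piece. By Lemma 3.1(b), (A2) and Cauchy's estimate, there is $\rho$ with $1/\rho\le\mathsf C$ such that $m_t$ and $F_t$ extend to the disc $|t|<2\rho$. They are pointwise holomorphic and uniformly bounded there, hence holomorphic with values in $L^\infty$. We choose $\rho$ small enough that

$$
\|m_t-m\|_\infty\le\frac1{2\kappa},\qquad \|F_t\|\le Ce^{C\kappa\omega}J_0.
$$

By (A1) and the Lax–Milgram lemma, $Qm_t$ is invertible on $\mathcal G$, and its inverse has norm at most $2\kappa$. Define the affine map

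$$
P_t(W)=W-(Qm_t|_{\mathcal G})^{-1}Q\big(m_tW-(i\omega)^{-1}F_t\big).
$$

It is holomorphic in $t$, and its linear part has norm at most $C\kappa^2$. By construction, $P_t(W)$ is the unique $V\in W+\mathcal G$ with $Q(i\omega m_tV-F_t)=0$.

*Step 2: the orbit modulo gradients.* Let $X=\partial_t\Phi_t|_{t=0}$. Then $X\circ\chi=y_i(1-y_i)\partial_{y_i}\chi$, so $|X|\le C$. By Lemma 3.1(b), the maps $(\Phi_t-\mathrm{id})/t$ are uniformly Lipschitz for small real $t$. Hence $X$ is Lipschitz.

For a smooth field $v$, Cartan's formula gives, on each cell,

$$
\Phi_t^*v-v=\int_0^t(\operatorname{curl}\Phi_\tau^*v)\times X\,d\tau+\nabla\int_0^t(X\cdot v)\circ\Phi_\tau\,d\tau.
$$

The scalar potential on the right is Lipschitz across the cells. It has compact support in $\Omega$ if $v$ does. By density and the closedness of $\mathcal G$,

$$
U_t-W_t\in\mathcal G,\qquad\text{where}\quad W_t=U+\int_0^t(\operatorname{curl}U_\tau)\times X\,d\tau. \tag{5.2}
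$$

*Step 3: the differential equation.* Equations (2.2) and (5.1) give $Q(i\omega m_tU_t-F_t)=0$. Together with (5.2), this shows that $U_t=P_t(W_t)$ for real $|t|<2\rho$. Using (5.1) again,

$$
\frac{dW_t}{dt}=\big[\mathcal R\big(i\omega m_tP_t(W_t)-F_t\big)\big]\times X,\qquad W_0=U. \tag{5.3}
$$

This is a linear inhomogeneous equation in $L^2(\Omega)^6$, with coefficients holomorphic on the disc $|t|<2\rho$. Its linear part has norm at most $C\kappa^3\omega$, and its inhomogeneous part has norm at most $\mathsf Ce^{\mathsf C\omega}J_0$. The solution therefore extends holomorphically to the whole disc. Gronwall's inequality along rays gives $\|W_t\|\le\mathsf Ce^{\mathsf C\omega}A$.

It follows that $U_t=P_t(W_t)$ and $\mathcal R(i\omega m_tU_t-F_t)$ extend holomorphically, with bounds of the same form. For real $t$ this pair lies in the graph of $\operatorname{curl}$ on $\mathcal X$. The graph is a closed subspace, so the pair lies in it for all $|t|<2\rho$. Hence $U_t$ is holomorphic with values in $\mathcal X$.

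Finally, for $r\in\mathbb R$, the function $z\mapsto\Phi_r^*U_z$ extends the orbit to the disc of radius $2\rho$ about $r$. These extensions agree on overlaps by the identity theorem. Lemma 3.1(a) gives the stated bound on the strip. ∎

### 5.2. Proof of Lemma 3.3

We treat the two members of the pair separately and call either one $w$. Extend it smoothly to $\mathcal B$, by zero in the case of the first member. We regard $w$ as a 1-form and its curl as the 2-form $dw$.

*Step 1: weighted bounds.* Write a form on a unit cube as $\hat u=\sum_I\hat u_I\,dy_I$, and put $\ell_I=\prod_{i\in I}\ell_i$. Say that $\hat u$ is *$B$-bounded* on a set if $|\hat u_I|\le B\ell_I$ there for all $I$.

By (3.2), if $|u|\le B$, then $\chi^*u$ is $\mathsf CB$-bounded. Conversely, on a regular cube a $B$-bounded form is the pull-back of a form with $|u|\le\mathsf CB$.

By (3.3), $\widehat\Phi_t^*$ multiplies the weighted bound on a cube by at most $e^{C|t|}$. Hence

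$$
\widehat S=\int_{\mathbb R^3}k(t_1)k(t_2)k(t_3)\,\widehat\Phi_t^*\,dt
$$

multiplies it by at most $Cb^3$. The operator $\widehat S$ commutes with $d$, and $\widehat S\chi^*w=\chi^*Sw$ on the regular cubes whose cell lies in $\Omega$. The form $\widehat S\chi^*w$ is smooth on each closed unit cube, and its tangential traces match across cubes.

*Step 2: the interpolant.* Let $\psi:[0,1]\to[0,1]$ be the continuous function that equals $0$ on $[0,2^{-L}]$, equals $y$ on $[2^{1-L},1-2^{1-L}]$, equals $1$ on $[1-2^{-L},1]$, and is affine on the two remaining intervals. Let $\Psi$ apply $\psi$ to each $y_i$ on every unit cube.

We have $0\le\psi'\le2$. If $y$ and $y'$ lie in the same mesh interval, then $\psi(y)\le2y'$ and $1-\psi(y)\le2(1-y')$. So (3.3) shows that a $B$-bounded form on a cube satisfies, on each box $\widehat K$ of that cube,

$$
\sup_{\widehat K}|(\Psi^*\hat u)_I|\le CB\min_{\widehat K}\ell_I. \tag{5.4}
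$$

The minimum on the right is what makes interpolation stable on collapsing elements.

On an interval, let $\pi^0$ be interpolation at the $p+1$ Chebyshev–Lobatto points, and let $\pi^1f=(\pi^0\!\int f)'$. Both operators reproduce polynomials of degree $p-1$. By the bound on the Lebesgue constant and Markov's inequality, both have maximum norm at most $Cp^C$.

On each box, let $\Pi$ interpolate $\hat u_I$ by $\pi^1$ in the variables belonging to $I$ and by $\pi^0$ in the others. Then $\Pi$ commutes with $d$. It preserves the matching of tangential traces, because $\pi^0$ interpolates at the endpoints. Set

$$
\hat v=\Pi\Psi^*\widehat S\chi^*w,\qquad\text{so that}\qquad d\hat v=\Pi\Psi^*\widehat S\chi^*dw.
$$

By (5.4), both forms have finite weighted bounds on every cube, regular or not. Put $B_w=\|w\|_\infty+\|\operatorname{curl}w\|_\infty$. On regular cubes whose cell lies in $\Omega$, both forms are $\mathsf Cp^Cb^3B_w$-bounded.

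*Step 3: conformity.* Define $v$ on the cells by $\chi^*v=\hat v$. Then $v$ and its cellwise derivative $dv$ are bounded. For a smooth 1-form $\phi$ supported in the interior of $\mathcal B$,

$$
\int_{\mathcal B}(dv\wedge\phi-v\wedge d\phi)=\int_{\widehat{\mathcal B}}\big(d\hat v\wedge\chi^*\phi-\hat v\wedge\chi^*d\phi\big)=0.
$$

The first equality is a change of variables on the regular cubes. On the other cubes the integrand vanishes, since the weighted bounds dominate it by a multiple of $\ell_1\ell_2\ell_3=0$. The second equality is Stokes' theorem on the boxes, where the interior traces cancel.

Thus $v\in H(\operatorname{curl};\mathcal B)$, and $v|_\Omega\in V_{L,p}$. All our operations act cube by cube. For the first member of the pair, $v$ therefore vanishes on the cells outside $\Omega$, and $v|_\Omega\in H_0(\operatorname{curl};\Omega)$.

*Step 4: outer boxes.* Call a box *inner* if it lies in $[2^{1-L},1-2^{1-L}]^3$, and *outer* otherwise. The Jacobian of $\chi$ is at most $8$, so the images of the outer boxes have total volume at most $\mathsf C2^{-L}$. There we use only the weighted bounds from Steps 1 and 2. Their contribution to $\|Sw-v\|_{\rm curl}$ is at most

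$$
\mathsf Cp^Cb^32^{-L/2}B_w. \tag{5.5}
$$

*Step 5: inner boxes.* Here $\Psi$ is the identity. Let $\hat u$ be $\chi^*w$ or $\chi^*dw$, so that $\hat u$ is $B$-bounded on the cube with $B=\mathsf CB_w$.

In the coordinates $\sigma_i=\log(y_i/(1-y_i))$, the components of $\hat u$ are $\tilde u_I=\hat u_I\prod_{i\in I}y_i(1-y_i)$. They are bounded by $B\varpi_I$, where

$$
\varpi_I=\ell_I\prod_{i\in I}y_i(1-y_i),\qquad \varpi_I(\sigma)\le e^{C|\sigma-\sigma'|}\varpi_I(\sigma')
$$

by (3.3). The flows are translations in $\sigma$. The corresponding component of $\widehat S\hat u$ is therefore the entire function

$$
\int_{\mathbb R^3}\prod_{j=1}^3k(t_j-\sigma_j)\,\tilde u_I(t)\,dt. \tag{5.6}
$$

Let $y^0$ be the center of an inner box $\widehat K$, with coordinates $\sigma^0$. Consider the complex polydisc about $y^0$ whose radii are the side lengths of $\widehat K$. On it,

$$
|y_i-y_i^0|\le\tfrac23\min\{y_i^0,\,1-y_i^0\}.
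$$

Hence $\sigma$ is holomorphic there, $|\sigma-\sigma^0|\le C$, and $|y_i(1-y_i)|$ is comparable to its value at $y^0$. Equations (3.6) and (5.6) give

$$
|(\widehat S\hat u)_I|\le Ce^{Cb}B\,\ell_I(y^0)\qquad\text{on the polydisc.}
$$

The box lies in the concentric polydisc with half the radii. The Taylor polynomial of degree $p-1$ in each variable therefore approximates $(\widehat S\hat u)_I$ on $\widehat K$ within $Ce^{Cb}2^{-p}B\ell_I(y^0)$.

The operator $\Pi$ reproduces this polynomial, and $\ell_I(y^0)\le C\ell_I$ on $\widehat K$ by (3.3). So $(I-\Pi)\widehat S\hat u$ is $Cp^Ce^{Cb}2^{-p}B$-bounded on $\widehat K$. By Step 1, the inner boxes contribute at most $\mathsf Cp^Ce^{Cb}2^{-p}B_w$. Adding (5.5) proves the lemma. ∎

## Appendix A. Proof of Lemma 3.4

We first bound $m$ as a multiplier on $H^{1/4}$. Let $r(x)$ be the distance from $x$ to the union of the $n$ planes. By Cauchy's estimate, $|m(x)-m(x')|\le C\kappa^2|x-x'|$ when $|x-x'|<r(x)$. Therefore

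$$
\int_\Omega\frac{|m(x)-m(x')|^2}{|x-x'|^{7/2}}\,dx'\le C\kappa^4\big(1+r(x)^{-1/2}\big).
$$

Extend $V\in H^{1/4}(\Omega)^6$ to $\mathbb R^3$ and apply the fractional Hardy inequality to each plane. This gives

$$
\int_\Omega|V|^2r^{-1/2}\,dx\le C_\Omega n\|V\|_{H^{1/4}}^2.
$$

The Slobodeckij formula for the norm now yields

$$
\|mV\|_{H^{1/4}}\le\mathsf C\|V\|_{H^{1/4}},\qquad \|F\|_{H^{1/4}}\le\mathsf C\omega J_0. \tag{A.1}
$$

The second bound follows in the same way, using $|\nabla J|\le C\kappa\omega J_0$ on each piece.

Let $\mathcal K=Q(I-\kappa^{-3}m)$. By (A1) and $|m|\le\kappa$, its norm on $L^2$ is at most $(1-\kappa^{-4})^{1/2}$. By (F1) and (A.1), its norm on $H^{1/4}$ is at most $\mathsf C$.

Equip $H^s=[L^2,H^{1/4}]_{4s}$ with the complex interpolation norm. On this space,

$$
\|\mathcal K\|\le(1-\kappa^{-4})^{(1-4s)/2}\,\mathsf C^{4s}\le1-\tfrac18\kappa^{-4}
$$

for a suitable $s>0$ with $1/s\le\mathsf C$.

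Equations (2.1) and (2.2) give $Q(i\omega mU-F)=0$, which we rewrite as

$$
(I-\mathcal K)QU=\kappa^{-3}Q\big((i\omega)^{-1}F-m(I-Q)U\big).
$$

By (F1), (F2) and (A.1), the right side has $H^{1/4}$ norm at most $\mathsf C\omega A$. The Neumann series for $(I-\mathcal K)^{-1}$ converges in both $L^2$ and $H^s$. Hence $\|U\|_{H^s}\le\mathsf C\omega A$, and (2.1) gives $\|\operatorname{curl}U\|_{H^s}\le\mathsf C\omega^2A$.

Interpolating the first two bounds in (F3) shows that $\|\mathcal MV-V\|\le C_\Omega\delta^s\|V\|_{H^s}$ for both mollifiers. Apply this to $U$ and $\operatorname{curl}U$ to obtain the first estimate of the lemma. The second follows from the last bound in (F3) and $\|U\|_{\rm curl}\le C\kappa\omega A$. ∎
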